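\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\bW}{\overline{W}}
\newcommand{\wt}{\widetilde}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\begin{document}
\title{The Lifting Property and Property FD for virtually special groups}
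\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a virtually compact special group has Kirchberg's (Local) Lifting Property if and only if it has Lubotzky--Shalom's Property FD, if and only if it does not contain $F_2\times F_2$. In particular, both properties hold for all cubulated hyperbolic groups, and for all right-angled Artin groups whose defining graph has no induced square. The latter answers a question of Fournier-Facio and Willett. It follows that these groups are very flexibly stable. Along the way, we show that every finite-dimensional unitary representation of a right-angled Artin group can be approximated by representations with finite image.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a countable group, with full group $C^*$-algebra $C^*\Gamma$. This paper concerns two kinds of approximation in the unitary representation theory of $\Gamma$. Kirchberg's \emph{lifting property} (LP) and \emph{local lifting property} (LLP) \cite{Kir93} say roughly that approximate representations are close to corners of genuine ones. \emph{Property FD} of Lubotzky--Shalom \cite{LS} says that genuine representations are limits of representations with finite image, and the weaker \emph{property RFD} says that they are limits of finite-dimensional ones. Together, these properties imply very flexible stability. We recall the definitions in Section \ref{s:bg}.

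The main theorem of Fournier-Facio and Willett \cite[Theorem 1.2]{FFW} gives the LP and property FD for finitely generated groups in five classes: $3$-manifold groups, virtually free-by-cyclic groups, certain one-relator groups, limit groups, and right-angled Artin groups on chordal graphs. On the negative side, $F_2\times F_2$ is not RFD, as a consequence of \cite{MIP}. Recently Roydor \cite{Roy}, Ioana \cite{Ioa} and Ma \cite{Ma} showed that it does not have the LLP either. This left open the right-angled Artin groups whose defining graph has no induced square, beginning with the pentagon: see \cite[Question 1.7]{FFW} and the introduction of \cite{Ioa}.

\subsubsection*{A dichotomy for virtually special groups}

A group is \emph{virtually compact special} if some finite-index subgroup is the fundamental group of a compact special cube complex, in the sense of Haglund--Wise \cite{HW}. We show that in this class, $F_2\times F_2$ is the only obstruction to any of the properties above.

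\begin{theorem}\label{main}
Let $\Gamma$ be a virtually compact special group. The following are equivalent.
\begin{enumerate}[(i)]
\item $\Gamma$ has no subgroup isomorphic to $F_2\times F_2$.
\item $\Gamma$ has the LP.
\item $\Gamma$ has the LLP.
\item $\Gamma$ has property FD.
\item $\Gamma$ is RFD.
\item $\Gamma$ is very flexibly stable with respect to the operator norm.
\end{enumerate}
When they hold, $\Gamma$ is very flexibly stable with respect to every sequence of normalized unitarily invariant norms, and the approximating representations can be chosen to have finite image.
\end{theorem}

\begin{corollary}\label{examples}
The following groups have the LP and property FD.
\begin{enumerate}[(i)]
\item Right-angled Artin groups on finite graphs with no induced square. All other right-angled Artin groups fail both the LLP and RFD.
\item Hyperbolic groups that act properly and cocompactly on a CAT(0) cube complex. These include finitely presented $C'(1/6)$ small cancellation groups, random groups at density less than $1/6$, and cocompact standard arithmetic lattices in $SO(n,1)$ for all $n\geq 2$.
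\end{enumerate}
\end{corollary}

\begin{proof}
A right-angled Artin group is compact special, and it contains $F_2\times F_2$ exactly when its graph has an induced square \cite{Kam}. A hyperbolic group does not contain $\Z^2$, and it is virtually compact special if it is cubulated \cite{Agol}. For the listed examples see \cite{Wise04,OW,BHW}.
\end{proof}

The groups in \cite[Theorem 1.2]{FFW} are all built from free groups by directed unions and amenable extensions, and their second $\ell^2$-Betti numbers vanish. By contrast, that of the pentagon group is $1$ \cite{DL}. Theorem \ref{main} does not contain all of \cite[Theorem 1.2]{FFW}, since some graph manifold groups and free-by-cyclic groups are not virtually special.

\subsubsection*{Dilations and finite images}

Theorem \ref{main} rests on two independent results. The first is a strong form of very flexible stability, with coefficients in any $C^*$-algebra.

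\begin{definition}\label{dil def}
A finitely presented group $\Gamma=\langle s_1,\dots,s_m\mid r_1,\dots,r_l\rangle$ is \emph{dilatable} if for every $\epsilon>0$ there is $\delta>0$ with the following property. Let $B$ be a unital $C^*$-algebra, and let $u_1,\dots,u_m\in M_n(B)$ be unitaries with $\|r_j(u)-1\|\le\delta$ for all $j$. Then for some $n'$ there are a homomorphism $\rho\colon\Gamma\to U(M_{n'}(B))$ and an isometry $v\in M_{n',n}(B)$ with $\|\rho(s_i)v-vu_i\|\le\epsilon$ for all $i$.
\end{definition}

\begin{theorem}\label{dil thm}
A virtually compact special group that does not contain $F_2\times F_2$ is dilatable.
\end{theorem}

The second result holds for all right-angled Artin groups.

\begin{theorem}\label{fin thm}
Let $A$ be a finitely generated right-angled Artin group, and let $u$ be a unitary representation of $A$ on a finite-dimensional space $H$. Then there are finite-dimensional unitary representations $\rho_i\colon A\to U(K_i)$ with finite image, and isometries $v_i\colon H\to K_i$, such that $\|\rho_i(g)v_i-v_iu(g)\|\to0$ for all $g\in A$.
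\end{theorem}

To prove Theorem \ref{dil thm}, we view an approximate representation as an almost flat bundle on a cube complex, and flatten it across one hyperplane at a time. By induction this can be done on a thick collar of the hyperplane. The difficulty is to extend the result to the rest of the complex. In the hyperbolic case, the hyperplanes that do not cross the collar touch it only in bounded pieces. The extension then depends on only finitely many matrix coefficients, and we can prescribe these exactly.

Several of our tools are adapted from earlier work. Construction \ref{completion} is a linear form of the canonical completion of Haglund--Wise \cite{HW}. Lemma \ref{damping} builds on the colour-length positive definite functions of Bo\.zejko--Gal--M\l otkowski \cite{BGM}. The averaging in Section \ref{s:general} plays the role of the amenable extension theorems of \cite{LS,FFW}. Lemma \ref{cutoff} is a version of Voiculescu's homotopy argument for quasidiagonality \cite{Voi}; compare \cite[Proposition 7.4.5]{BO} and \cite{Atk}. Lemma \ref{eppa} is a linear analogue of Hrushovski's theorem \cite{Hru}. Its proof combines approximation by permutations, as in \cite{LS}, with Bowen's method of rational weights \cite{Bow}.

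\subsubsection*{Open questions}

The groups of \cite[Theorem 1.2]{FFW} also have Kechris's property MD. Our dilations are linear, and do not give this.

\begin{question}
Does the right-angled Artin group on the pentagon have property MD?
\end{question}

We also use cocompactness throughout.

\begin{question}
Does every subgroup of a right-angled Artin group that does not contain $F_2\times F_2$ have the LLP? Is it RFD?
\end{question}

\subsubsection*{Outline of the paper}

Section \ref{s:bg} contains background. We prove Theorem \ref{dil thm} for hyperbolic groups in Section \ref{s:hyp}, and in general in Section \ref{s:general}. In Section \ref{s:lp} we deduce the LP and RFD. In Section \ref{s:fd} we prove Theorem \ref{fin thm}, which upgrades RFD to FD. Section \ref{s:end} completes the proof of Theorem \ref{main}.

\section{Background}\label{s:bg}

\subsection{The (L)LP, property (R)FD, and stability}

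A countable group $\Gamma$ has the \emph{LP} if every contractive completely positive (ccp) map from $C^*\Gamma$ to a quotient $C^*$-algebra $B/J$ lifts to a ccp map into $B$. It has the \emph{LLP} if such lifts exist on each finite-dimensional operator system in $C^*\Gamma$. It is \emph{RFD} if its finite-dimensional representations separate the points of $C^*\Gamma$, and \emph{FD} if those with finite image do. This is equivalent to density in the Fell topology \cite[Theorem 5.6]{FFW}.

Fix a normalized unitarily invariant norm on each matrix algebra. An \emph{asymptotic representation} is a sequence of maps $\phi_i\colon\Gamma\to U(n_i)$ such that $\phi_i(gh)-\phi_i(g)\phi_i(h)$ tends to zero in these norms for all $g,h$. The group is \emph{very flexibly stable} if for every such sequence there are finite-dimensional representations $\rho_i$ and isometries $v_i$ such that $v_i^*\rho_i(g)v_i-\phi_i(g)$ tends to zero for all $g$. Below, $\|\cdot\|$ is always the operator norm.

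\begin{theorem}\label{known}
The following hold for countable groups.
\begin{enumerate}[(i)]
\item The LLP and RFD pass to subgroups. A group has the LP, respectively FD, if a finite-index subgroup does \cite[Corollaries 3.17, 4.1 and 5.16, Remark 5.12]{FFW}.
\item A group with the LLP and FD is very flexibly stable for every sequence of normalized unitarily invariant norms, and the $\rho_i$ can be chosen to have finite image \cite[Theorem 7.11]{FFW}.
\item The group $F_2\times F_2$ does not have the LLP \cite{Roy,Ioa,Ma}. It is not RFD, by \cite{MIP} and \cite[Proposition 3.19]{Oza}. \qed
\end{enumerate}
\end{theorem}

\subsection{Special cube complexes}

Cube complexes are nonpositively curved, and distances are measured in the $1$-skeleton. A local isometry is $\pi_1$-injective on each component, and lifts to a convex embedding of universal covers. For a hyperplane $k$, we write $V(k)$ for the set of endpoints of the edges dual to $k$. In a CAT(0) cube complex this set is convex.

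\begin{definition}
A compact cube complex is \emph{tidy} if the following hold.
\begin{enumerate}[(T1)]
\item No edge is a loop, and all hyperplanes are two-sided.
\item Distinct edges at a vertex are dual to distinct hyperplanes.
\item Two edges at a vertex that are dual to crossing hyperplanes span a square.
\end{enumerate}
\end{definition}

Every compact special cube complex has a tidy finite cover: take a cover that is both $A$-special and $C$-special \cite[Section 3]{HW}. A compact complex with a local isometry to a tidy complex is tidy.

Let $X$ be tidy, with set of hyperplanes $I$. We \emph{label} each edge by its dual hyperplane. We write $k\sim l$ if $k$ and $l$ cross, and $\lk(k)=\{l:l\sim k\}$. Let $A$ and $W$ be the right-angled Artin and Coxeter groups of the graph $(I,\sim)$. For $T\subseteq I$, let $A_T$ and $W_T$ be the subgroups generated by $T$. Choose a transverse orientation for each hyperplane. If $X$ is connected, reading labels along loops then defines an injective homomorphism $\pi_1X\to A$ \cite{HW}.

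Let $X_T$ be the subcomplex consisting of all vertices, and all cubes whose edges have labels in $T$. It is locally convex.

\subsection{Connections}

Let $B$ be a unital $C^*$-algebra and let $Y$ be a finite cell complex. A \emph{connection} $H$ on $Y$ assigns to each vertex $x$ a Hilbert module $H_x=B^{n_x}$. To each oriented edge $e$ from $x$ to $y$ it assigns a unitary $\tau^H_e\colon H_x\to H_y$, with $\tau^H_{\bar e}=(\tau^H_e)^*$. All operators between such modules are matrices over $B$. We write $\tau^H_\gamma$ for the transport along an edge path $\gamma$.

The connection is \emph{$\delta$-flat} if $\|\tau^H_\gamma-1\|\le\delta$ whenever $\gamma$ is the boundary of a $2$-cell, and \emph{flat} if it is $0$-flat. An \emph{$\epsilon$-embedding} of $H$ in a connection $K$ is a family of isometries $v_x\colon H_x\to K_x$ with $\|\tau^K_ev_x-v_y\tau^H_e\|\le\epsilon$ for every edge $e$ from $x$ to $y$. Errors add when embeddings are composed.

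We call $Y$ \emph{dilatable} if for every $\epsilon>0$ there is $\delta>0$ such that every $\delta$-flat connection on $Y$, over any $B$, has an $\epsilon$-embedding in a flat connection.

\begin{lemma}\label{basic}
Definition \ref{dil def} does not depend on the presentation. A finite complex is dilatable if and only if the fundamental groups of its components are. A group with a dilatable finite-index subgroup is dilatable.
\end{lemma}

\begin{proof}
If $v$ intertwines the generators up to $\epsilon$, then it intertwines a word of length $\ell$ up to $\ell\epsilon$. A fixed consequence of the relators holds up to a fixed multiple of $\delta$. Hence Definition \ref{dil def} is invariant under Tietze transformations.

On a connected complex, identify all fibres by transport along a spanning tree. A $\delta$-flat connection becomes a tuple of unitaries as in Definition \ref{dil def}, and the two notions of embedding agree up to a constant factor in $\epsilon$.

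Finally, let $p\colon Y'\to Y$ be a cover of degree $d$. Suppose that the pullback of $H$ has an $\epsilon$-embedding $v$ in a flat connection $K$. Then the maps $d^{-1/2}(v_y)_{p(y)=x}$ form an $\epsilon$-embedding of $H$ in the flat connection with fibres $\bigoplus_{p(y)=x}K_y$.
\end{proof}

A \emph{symmetry} is a self-adjoint unitary. We pass between connections and symmetries as follows.

\begin{construction}\label{completion}
Let $X$ be tidy, let $Y\to X$ be a local isometry with $Y$ compact, and pull the labels back to $Y$. For $k\in I$ and a vertex $x$ of $Y$, let $kx$ be the other end of the $k$-edge at $x$, or $x$ itself if there is no such edge. Suppose $k\sim l$. By (T3), an orbit of $\langle k,l\rangle$ is either the vertex set of a square or is fixed pointwise by one of $k$ and $l$. So $W$ acts on the vertices of $Y$.

Given a connection $H$ on $Y$, put $\cH=\bigoplus_xH_x$. Let $u_k^H$ be the symmetry of $\cH$ that acts on $H_x$ by transport along the $k$-edge at $x$, and as the identity if there is none. If $H$ is $\delta$-flat, then $\|[u^H_k,u^H_l]\|\le\delta$ for $k\sim l$. In particular, a flat connection gives a representation of $W$. The same applies when the fibres are arbitrary Hilbert spaces.

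Conversely, let $(w_k)_{k\in T}$ be symmetries of $B^n$ with $\|[w_k,w_l]\|\le\delta$ for $k\sim l$. Assigning $B^n$ to every vertex and $w_k$ to every $k$-edge gives a $\delta$-flat connection on $X_T$, which we call \emph{constant}. Let $H$ be a connection on $X_T$. An isometry $v\colon\cH\to B^n$ with $\|w_kv-vu^H_k\|\le\epsilon$ for all $k\in T$ restricts to an $\epsilon$-embedding of $H$ in this constant connection.
\end{construction}

\section{Hyperbolic groups}\label{s:hyp}

In this section we prove the following.

\begin{theorem}\label{hyp}
A connected tidy cube complex with hyperbolic fundamental group is dilatable.
\end{theorem}

\subsection{Collars}

Hyperbolicity enters only through the next lemma.

\begin{lemma}\label{collar}
Let $X_0$ be a connected tidy cube complex with hyperbolic fundamental group. There are a finite cover $X$, an integer $D\geq1$, and for each hyperplane $h$ of $X$ a set of hyperplanes $S(h)\supseteq\{h\}\cup\lk(h)$, with the following properties.
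\begin{enumerate}[(a)]
\item Every edge loop in $X$ of length at most $4D$ is null-homotopic.
\item Let $h\in T\subseteq I$ and $S=T\cap S(h)$. Let $N$ be a component of $X_S$ containing an $h$-edge. Then $\pi_1N$ is isomorphic to the fundamental group of a component of $X_{T\cap\lk(h)}$.
\item With $T,S,N$ as in (b), let $k\in T\setminus S$ and $x\in N\cap V(k)$. Then the component of $X_{S\cap\lk(k)}$ containing $x$ is simply connected and has diameter at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma_0=\pi_1X_0$ act on the universal cover $\wt X$. For hyperplanes of $\wt X$, write $d(\tilde h,\tilde k)$ for the distance between $V(\tilde h)$ and $V(\tilde k)$. Choose an integer $R\geq1$ such that each side of a geodesic quadrilateral lies within $R$ of the union of the other three. Put $R_1=(R+1)\dim\wt X$ and $D=2(R_1+R)+2$.

For a hyperplane $\tilde h$, let $\wt N(\tilde h)$ be the set of vertices that can be reached from $V(\tilde h)$ by crossing only hyperplanes $\tilde\jmath$ with $d(\tilde h,\tilde\jmath)\le R$. We claim that it lies within $R_1$ of $V(\tilde h)$. Indeed, a vertex $y\in\wt N(\tilde h)$ is separated from $V(\tilde h)$ by exactly $d(y,V(\tilde h))$ hyperplanes, all within $R$ of $\tilde h$. A nested family of these has at most $R+1$ members, and a pairwise crossing family has at most $\dim\wt X$ members. The claim follows from Dilworth's theorem.

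Next, we have
\begin{equation}\label{bounded}
d(\tilde h,\tilde k)>R\quad\Longrightarrow\quad\mathrm{diam}\bigl(V(\tilde k)\cap\wt N(\tilde h)\bigr)\le D.
\end{equation}
Otherwise, take $y_1,y_2$ in this set at distance more than $D$, and let $z_1,z_2$ be nearest points of $V(\tilde h)$. Some vertex of a geodesic $[y_1,y_2]\subseteq V(\tilde k)$ is further than $R_1+R$ from both ends. It is therefore within $R$ of $[z_1,z_2]\subseteq V(\tilde h)$, a contradiction.

The quasiconvex subgroups of $\Gamma_0$ are separable \cite[Theorem 1.3]{HW}. Hence all double cosets of quasiconvex subgroups are closed in the profinite topology \cite[Theorem 1.1]{Min}. This applies to hyperplane stabilizers. There are finitely many $\Gamma_0$-orbits of pairs $(\tilde h,\tilde\jmath)$ with $d(\tilde h,\tilde\jmath)\le R_1$. For each such pair, the set of $g\in\Gamma_0$ with $d(\tilde h,g\tilde\jmath)\le R_1$ is a finite union of double cosets of $\Stab(\tilde h)$ and $\Stab(\tilde\jmath)$. So there is a finite-index normal subgroup $\Gamma$ such that
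\begin{equation}\label{sep}
g\in\Gamma,\quad d(\tilde h,\tilde\jmath)\le R_1,\quad d(\tilde h,g\tilde\jmath)\le R_1\quad\Longrightarrow\quad g\in\Stab(\tilde h)\Stab(\tilde\jmath).
\end{equation}
By residual finiteness we may also assume that $X=\Gamma\backslash\wt X$ satisfies (a).

Given $h$, choose a lift $\tilde h$, and let $S(h)$ consist of the images of the hyperplanes within $R$ of $\tilde h$. Consider an edge at a vertex of $\wt N(\tilde h)$ with label in $S(h)$. Its dual hyperplane $\tilde\jmath$ is within $R_1$ of $\tilde h$, and has a $\Gamma$-translate within $R$ of $\tilde h$. By \eqref{sep}, $d(\tilde h,\tilde\jmath)\le R$. Thus $\wt N(\tilde h)$ is the vertex set of a component of the preimage of $X_{S(h)}$.

Now let $N$ be as in (b). Choose a component $\wt N$ of its preimage that contains an edge dual to $\tilde h$. Its vertices lie in $\wt N(\tilde h)$. If $g\in\Gamma$ preserves $\wt N$, then $d(\tilde h,g\tilde h)\le R_1$. So $g$ fixes $\tilde h$ by \eqref{sep}, and it preserves the two sides of $\tilde h$ by (T1). Therefore $\wt N$ has the same stabilizer in $\Gamma$ as the part of $\wt N\cap V(\tilde h)$ on one side of $\tilde h$. By convexity and (T3), that part is the vertex set of a component of the preimage of $X_{T\cap\lk(h)}$. This proves (b).

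For (c), lift $x$ to $\tilde x\in\wt N$, and let $\tilde k$ be the lift of $k$ with $\tilde x\in V(\tilde k)$. As $k\notin S(h)$, we have $d(\tilde h,\tilde k)>R$. By (T3), the component through $\tilde x$ of the preimage of $X_{S\cap\lk(k)}$ has its vertices in $V(\tilde k)\cap\wt N(\tilde h)$. It is convex, and has diameter at most $D$ by \eqref{bounded}. By (a), its stabilizer in $\Gamma$ is trivial.
\end{proof}

\subsection{A damping representation}

We will make room for corrections by tensoring with a representation that has an almost invariant vector. Fix $S\subseteq I$. For $U\subseteq S$, let $r_U\colon W_S\to W_U$ be the retraction that kills the other generators. Let $M$ be the finite-index subgroup of $W_S$ consisting of elements that fix all vertices of $X$ and lie in the commutator subgroup. Put
\[\bW=W_S\Big/\bigcap_{U\subseteq S}r_U^{-1}(M).\]
This is a finite group that acts on the vertices of $X$, and each $r_U$ descends to a retraction onto the image $\bW_U$ of $W_U$. It follows that $\bW_U\cap\bW_{U'}=\bW_{U\cap U'}$. So each $g\in\bW$ has a \emph{support} $\supp(g)$, the least $U$ with $g\in\bW_U$.

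Let $\cC$ be the set of all cosets $g\bW_U$ with $g\in\bW$ and $U\subseteq S$. A coset determines its \emph{type} $U$, because $\bW$ maps onto $(\Z/2)^S$. Let $\lambda$ be the permutation representation of $\bW$ on $L=\ell^2(\cC)$. Fix $q\in(0,1)$, and for $C\in\cC$ put
\[f_C=\sum_{C'\supseteq C}\Bigl(q^{|\mathrm{type}(C')|}(1-q)^{|S\setminus\mathrm{type}(C')|}\Bigr)^{1/2}\delta_{C'}.\]
By triangularity these vectors form a basis of $L$, and $\lambda_gf_C=f_{gC}$. There is a coset of type $U$ containing both $a\bW_P$ and $b\bW_{P'}$ exactly when $U\supseteq P\cup P'\cup\supp(a^{-1}b)$, and it is then unique. Hence the Gram matrix of the basis is
\begin{equation}\label{gram}
G(a\bW_P,b\bW_{P'})=q^{|P\cup P'\cup\supp(a^{-1}b)|}.
\end{equation}
In particular $\xi=f_{\{1\}}$ is a unit vector, and $\langle\xi,\lambda_s\xi\rangle=q$ for $s\in S$.

Let $Q_U$ be the orthogonal projection onto $L_U=\mathrm{span}\{f_C:C\subseteq\bW_U\}$. It fixes $\xi$, and commutes with $\lambda_s$ for $s\in U$.

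\begin{lemma}\label{damping}
The projections $Q_U$ commute with each other.
\end{lemma}

\begin{proof}
Let $C=b\bW_P$. Write $b=b_1b_2$ with $b_1=r_U(b)$, so that $r_U(b_2)=1$. For $a\in\bW_U$ we have $r_U(a^{-1}b)=a^{-1}b_1$. Retractions do not enlarge supports, so
\[\supp(a^{-1}b)=\supp(a^{-1}b_1)\cup\supp(b_2).\]
Put $P'=P\cup\supp(b_2)$ and $C'=b_1\bW_{P'\cap U}$. Taking inner products with the basis of $L_U$ and using \eqref{gram} gives $Q_Uf_C=q^{|P'\setminus U|}f_{C'}$. If $C\subseteq\bW_{U'}$, then $C'\subseteq\bW_{U\cap U'}$. Thus $Q_UL_{U'}\subseteq L_{U\cap U'}$, and so $Q_UQ_{U'}=Q_{U\cap U'}$.
\end{proof}

\subsection{Flattening across a hyperplane}

\begin{proof}[Proof of Theorem \ref{hyp}]
By Lemma \ref{basic}, we may work with the cover $X$ from Lemma \ref{collar}. We show by induction on $|T|$ that $X_T$ is dilatable. This is clear if $T$ is empty.

Otherwise, fix $h\in T$ and put $S=T\cap S(h)$. Let $N$ be the union of the components of $X_S$ that contain an $h$-edge. By induction and Lemma \ref{collar}(b), both $X_{T\setminus\{h\}}$ and $N$ are dilatable. For $k\in T\setminus S$, write $S_k=S\cap\lk(k)$. Note that $h\notin S_k$, since $\lk(h)\subseteq S(h)$.

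Let $H$ be a $\delta$-flat connection on $X_T$, and write $u_k=u^H_k$ for the symmetries of $\cH$ given by Construction \ref{completion}.

\medskip\noindent\emph{Step 1: we may assume that $H$ is flat on $X_{T\setminus\{h\}}$.}
Given $\epsilon_1>0$, if $\delta$ is small then the restriction of $H$ to $X_{T\setminus\{h\}}$ has an $\epsilon_1$-embedding $v$ in a flat connection $K$. Regard $v$ as an isometry $\cH\to\cK=\bigoplus_xK_x$. Put $w_k=u_k^K$ for $k\ne h$, and $w_h=1+v(u_h-1)v^*$. Then $\|w_kv-vu_k\|\le\epsilon_1$ for all $k\in T$, and $\|[w_k,w_h]\|\le\delta+4\epsilon_1$ for $k\sim h$. So $H$ has an $\epsilon_1$-embedding in a constant connection that is $(\delta+4\epsilon_1)$-flat on $X_T$ and flat on $X_{T\setminus\{h\}}$. It suffices to treat connections of this kind.

\medskip\noindent\emph{Step 2: constants.}
Fix $q\in(0,1)$, and use the notation of the previous subsection. Choose $0<\beta\le1-q$ such that the matrix $G'=G-\beta1$ is positive. Put $\eta=\beta/|\cC|$, and fix $0<\epsilon_0\le\eta/(2D|X^{(0)}|)$. Take $\delta$ so small that $H|_N$ has an $\epsilon_0$-embedding $v^0$ in a flat connection $K^0$ on $N$. None of these choices depends on $H$ or on $B$.

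\medskip\noindent\emph{Step 3: prescribing coefficients on the collar.}
Call an edge path in $N$ \emph{short} if it has length at most $2D$ and contains no $h$-edge. By Lemma \ref{collar}(a) and $\pi_1$-injectivity, short paths with the same endpoints are homotopic in $X_{S\setminus\{h\}}$. So they have the same transport, both in $H$ and in any flat connection on $N$.

Define a self-adjoint operator $\kappa$ on $\cH_N=\bigoplus_{x\in N}H_x$ by
\[\kappa_{yx}=\tau^H_\gamma-(v^0_y)^*\tau^{K^0}_\gamma v^0_x\]
if $x\ne y$ and $\gamma$ is a short path from $x$ to $y$, and $\kappa_{yx}=0$ otherwise. Each entry has norm at most $2D\epsilon_0$, so $\|\kappa\|\le\eta$. For $x\in N$ put $K_x=K_x^0\oplus\cH_N$, with trivial transport on the second summand, and
\[v_x=\sqrt{1-\eta}\,v^0_x\ \oplus\ \bigl(\eta+(1-\eta)\kappa\bigr)^{1/2}\big|_{H_x}.\]
The other components of $X_S$ contain no $h$-edge, so $H$ is flat on them. There we put $K=H$ and $v_x=1$.

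Then $K$ is a flat connection on $X_S$. Since $\kappa_{xx}=0$, the $v_x$ are isometries, and they form an $(\epsilon_0+2\sqrt\eta)$-embedding. Moreover, for every short path $\gamma$ from $x$ to $y\neq x$, we have the exact identity
\begin{equation}\label{exact}
v_y^*\tau^K_\gamma v_x=(1-\eta)\tau^H_\gamma.
\end{equation}

\medskip\noindent\emph{Step 4: averaging over cosets.}
For a vertex $x$, let $\cC_x$ consist of $\{1\}$ and of all $C\in\cC$ such that $C\subseteq\bW_{S_k}$ for some $k\in T\setminus S$ with $x\in V(k)$. For $C\in\cC_x$ we define an operator $v_{x,C}\colon H_x\to K_x$.

If $x\notin N$, put $v_{x,C}=1$. Suppose that $x\in N$ and $g\in C$. By Lemma \ref{collar}(c), there is a short path $\gamma$ of length at most $D$ from $y=g^{-1}x$ to $x$. Put
\[v_{x,y}=\tau^K_\gamma v_y(\tau^H_\gamma)^*,\qquad v_{x,C}=\frac1{|C|}\sum_{g\in C}v_{x,g^{-1}x}.\]
In both cases $v_{x,\{1\}}=v_x$.

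For $x\in N$ and any $C,C'\in\cC$, let $c_x(C,C')$ be the proportion of pairs $(g,g')\in C\times C'$ with $g^{-1}x=g'^{-1}x$. For $x\notin N$, put $c_x(C,C')=1$. Then $c_{sx}(sC,sC')=c_x(C,C')$ for $s\in S$. Each $v_{x,y}$ is an isometry, and \eqref{exact} gives $v_{x,y}^*v_{x,y'}=1-\eta$ when $y\ne y'$. Hence
\begin{equation}\label{scalar}
v_{x,C}^*v_{x,C'}=1-\eta+\eta c_x(C,C')\qquad(C,C'\in\cC_x).
\end{equation}

Now let $k\in T\setminus S$, $x\in V(k)$, $C\subseteq\bW_{S_k}$ and $s\in S_k$. Then $sx\in V(k)$, and
\begin{equation}\label{equiv}
u^K_s\,v_{x,C}=v_{sx,sC}\,u_s\quad\text{on }H_x.
\end{equation}
This is trivial for $x\notin N$. For $x\in N$, it holds because $(sg)^{-1}sx=g^{-1}x$, and because all the transports involved can be taken in the component of $X_{S_k}$ containing $x$. That component is simply connected, and both connections are flat on it.

\medskip\noindent\emph{Step 5: an exact isometry.}
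For each vertex $x$, define a real symmetric matrix on $\cC$ by
\begin{align*}
G''_x(C,C')&=G(C,C')-\bigl(1-\eta+\eta c_x(C,C')\bigr)G'(C,C')\\
&=\beta\delta_{C,C'}+\eta\bigl(1-c_x(C,C')\bigr)G'(C,C').
\end{align*}
The entries of $G'$ lie in $[0,1]$ and $\eta|\cC|=\beta$, so $G''_x$ is positive. Put $f'_C=(G')^{1/2}\delta_C$ and $f''_{x,C}=(G''_x)^{1/2}\delta_C$ in $L$. For $s\in S$ we have $\lambda_sf'_C=f'_{sC}$ and $\lambda_sf''_{x,C}=f''_{sx,sC}$.

Let $\cK=\bigoplus_xK_x$ and $\cK'=(\cK\otimes L)\oplus(\cH\otimes L)$. Consider the submodule
\[\mathcal D=\bigoplus_xH_x\otimes\mathrm{span}\{f_C:C\in\cC_x\}\subseteq\cH\otimes L,\]
and define $\Theta\colon\mathcal D\to\cK'$ by
\[\Theta(\zeta\otimes f_C)=(v_{x,C}\zeta\otimes f'_C)\oplus(\zeta\otimes f''_{x,C})\qquad(\zeta\in H_x,\ C\in\cC_x).\]
By \eqref{scalar} and the definition of $G''_x$, this is an isometry.

\medskip\noindent\emph{Step 6: the representation.}
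For $k\in T\setminus S$, let $P_k=\frac12(1-u_k)\otimes Q_{S_k}$. This is a projection. Its range lies in $\bigoplus_{x\in V(k)}H_x\otimes L_{S_k}$, and hence in $\mathcal D$. Define symmetries of $\cK'$ by
\begin{align*}
\rho(s)&=(u^K_s\otimes\lambda_s)\oplus(u_s\otimes\lambda_s)&&(s\in S\setminus\{h\}),\\
\rho(h)&=(u^K_h\otimes\lambda_h)\oplus1,\\
\rho(k)&=1-2\Theta P_k\Theta^*&&(k\in T\setminus S).
\end{align*}
We check the commutation relations of $W_T$.
\begin{itemize}
\item Those within $S$ hold because $K$ is flat on $X_S$ and $H$ is flat on $X_{T\setminus\{h\}}$.
\item Let $k\sim l$ lie in $T\setminus S$. Then $u_k$ and $u_l$ commute, so $P_k$ and $P_l$ commute by Lemma \ref{damping}. As $\Theta$ is an isometry, $\rho(k)$ and $\rho(l)$ commute.
\item Let $k\in T\setminus S$ and $s\in S_k$, so $s\ne h$. Then $u_s\otimes\lambda_s$ commutes with $P_k$. By \eqref{equiv}, $\rho(s)\Theta=\Theta(u_s\otimes\lambda_s)$ on the range of $P_k$. So the symmetry $\rho(s)$ preserves the range of $\Theta P_k\Theta^*$, and therefore commutes with $\rho(k)$.
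\end{itemize}
Thus $\rho$ defines a flat constant connection on $X_T$.

Define an isometry $\iota\colon\cH\to\cK'$ by $\iota\zeta=\Theta(\zeta\otimes\xi)$. For $k\in T\setminus S$ we have $\rho(k)\iota=\iota u_k$, since $Q_{S_k}\xi=\xi$. For $s\in S$, we use $\|f''_{x,\{1\}}\|^2=\beta$ and $\|\lambda_sf'_{\{1\}}-f'_{\{1\}}\|^2=2(1-\beta-q)$ to obtain
\[\|\rho(s)\iota-\iota u_s\|\le(\epsilon_0+2\sqrt\eta)+\sqrt{2(1-q)}+2\sqrt\beta\le7\sqrt{1-q}.\]
So $H$ has a $7\sqrt{1-q}$-embedding in a flat connection. As $q$ can be taken arbitrarily close to $1$, the complex $X_T$ is dilatable.
\end{proof}

\section{Groups without $F_2\times F_2$}\label{s:general}

If there is no $F_2\times F_2$, then every product region has a factor with abelian fundamental group. We will cut these factors into bounded pieces, at a small cost, and so reduce to the hyperbolic case. By the \emph{intersection number} of a loop with a transversely oriented hyperplane we mean the signed number of crossings.

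\begin{lemma}\label{detect}
Let $X$ be a connected tidy cube complex. There is a finite cover $X_1$ with the following property. Suppose that a loop in $X_1$ projects to a homotopically non-trivial loop in a component $Z$ of some $X_U$, and that $\pi_1Z$ is abelian. Then the loop has non-zero intersection number with some hyperplane of $X_1$.
\end{lemma}

\begin{proof}
Fix such a component $Z$, and let $1\ne z\in\pi_1Z$. For each hyperplane $c$ of $Z$, the lifts of $c$ to $\wt Z$ are disjoint and define a dual tree. The distance in $\wt Z$ is the sum of the distances in these finitely many trees. The orbits of $z$ are unbounded, so $z$ has an axis in the tree of some $c$. The abelian group $\pi_1Z$ acts by translations on this axis. It also acts transitively on the edges of the tree, preserving their orientations. So the edges of the axis are coherently oriented, and $z$ has non-zero intersection number with $c$.

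Let $W$ act on the vertices of $Z$ as in Construction \ref{completion}. This defines a finite cover $X_Z$ of $X$ with vertex set $X^{(0)}\times Z^{(0)}$, in which the $k$-edge at $x$ lifts to an edge from $(x,y)$ to $(kx,ky)$. The diagonal is a copy of $Z$.

Assign to this oriented edge the signed crossing number of $c$ with the $k$-edge of $Z$ from $y$ to $ky$, or zero if $ky=y$. Opposite sides of a square receive the same value. So the resulting cocycle is a linear combination of intersection numbers with hyperplanes of $X_Z$. On the diagonal it is the intersection number with $c$.

There are finitely many choices of $Z$. Let $X_1$ be a finite regular cover of $X$ that covers the component of the diagonal in each $X_Z$. After applying a deck transformation, a loop as in the statement lies over the diagonal. Pulling back the cocycle above gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dil thm}]
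By Lemma \ref{basic}, we may assume that the group is $\pi_1X$ with $X$ connected and tidy. It then suffices to show that the cover $X_1$ from Lemma \ref{detect} is dilatable. Let $I_1$ be the set of its hyperplanes.

Consider the cover of $X_1$, possibly disconnected, with vertex set $X_1^{(0)}\times\Z^{I_1}$, in which crossing a hyperplane $k$ changes the $k$-th coordinate by $\pm1$ according to direction. For $n\geq 1$, let $Y$ be the subcomplex spanned by $X_1^{(0)}\times\{1,\dots,n\}^{I_1}$. The edges of a cube at a vertex change different coordinates, so $Y$ is locally convex. Hence $Y$ is tidy.

We claim that each component $Y_0$ of $Y$ has hyperbolic fundamental group. If not, then the $1$-skeleton of $\wt Y_0$ contains isometrically embedded $m\times m$ grids for all $m$ \cite[Theorem 3.1]{Gen}. Take $m=|Y^{(0)}|$. Let $U$ and $U'$ be the sets of hyperplanes of $X$ that label the horizontal and the vertical edges of such a grid, and let $x\in X$ be the image of a corner. Every member of $U$ crosses every member of $U'$, so $A_U$ and $A_{U'}$ generate their direct product. Therefore
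\[\pi_1(X_U,x)\times\pi_1(X_{U'},x)\le\pi_1(X,x).\]
Every non-abelian subgroup of a right-angled Artin group contains $F_2$ \cite{Bau}. So one of these factors is abelian, say the first.

The horizontal side of the grid at the chosen corner is a geodesic, and two of its vertices have the same image in $Y$. The segment between them gives a homotopically non-trivial loop in $Y$, which projects into the component of $X_U$ containing $x$. By the definition of $Y$, its image in $X_1$ has zero intersection number with every hyperplane. This contradicts Lemma \ref{detect}, and proves the claim.

By Theorem \ref{hyp}, $Y$ is dilatable. Let $\epsilon>0$, and let $H$ be a $\delta$-flat connection on $X_1$. If $\delta$ is small, then its pullback to $Y$ has an $\epsilon$-embedding $v$ in a flat connection $K$. Construction \ref{completion}, applied to $Y\to X_1$, gives symmetries $u^K_k$ of $\cK=\bigoplus_yK_y$ for $k\in I_1$. These define a flat constant connection on $X_1$. Consider the isometries
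\[H_x\to\cK,\qquad\zeta\mapsto n^{-|I_1|/2}\sum_{t\in\{1,\dots,n\}^{I_1}}v_{(x,t)}\zeta.\]
An edge of $X_1$ at $x$ lifts to $Y$ at $(x,t)$ for all but a proportion $1/n$ of the values of $t$. So these isometries form an $(\epsilon+2n^{-1/2})$-embedding. As $n$ and $\epsilon$ were arbitrary, $X_1$ is dilatable.
\end{proof}

\section{The LP and property RFD}\label{s:lp}

Throughout this section, $X$ is a connected tidy cube complex and $\Gamma=\pi_1(X,x_0)$. For each $g\in\Gamma$, fix an edge loop representing $g$. Given symmetries $w=(w_k)_{k\in I}$, write $w(g)$ for the transport along this loop in the associated constant connection.

To apply dilatability, we need to produce symmetries that almost commute in norm. Let $E=(\C^2)^{\otimes I}$. Let $\sigma_k$ and $\sigma_k'$ be two anticommuting symmetries acting on the $k$-th tensor factor, and let $e\in E$ be a unit vector fixed by every $\sigma_k$.

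\begin{lemma}\label{cutoff}
Let $(a_k)_{k\in I}$ be self-adjoint contractions in a unital $C^*$-algebra. Let $(c_i)$ be a sequence of positive contractions such that $[c_i,a_k]$, $c_i(a_k^2-1)$, and $c_i[a_k,a_l]$ for $k\sim l$, all tend to zero in norm. Put
\[b_{k,i}=c_i^{1/2}a_kc_i^{1/2}\otimes\sigma_k+(1-c_i^2)^{1/2}\otimes\sigma_k'.\]
Then for large $i$, $w_{k,i}=\mathrm{sign}(b_{k,i})$ is a symmetry. Moreover $\|w_{k,i}-b_{k,i}\|\to0$, and $\|[w_{k,i},w_{l,i}]\|\to0$ for $k\sim l$.
\end{lemma}

\begin{proof}
Continuous functions of $c_i$ asymptotically commute with each $a_k$. Up to errors that tend to zero, we therefore have
\[b_{k,i}^2=\bigl(1+c_i^2(a_k^2-1)\bigr)\otimes1\quad\text{and}\quad[b_{k,i},b_{l,i}]=c_i^2[a_k,a_l]\otimes\sigma_k\sigma_l.\qedhere\]
\end{proof}

\begin{proposition}\label{lp}
If $\Gamma$ is dilatable, then it has the LP.
\end{proposition}

\begin{proof}
Choose a surjection $F\to\Gamma$ from a finitely generated free group. Put $B=C^*F$, and let $p\colon B\to C^*\Gamma$ be the quotient map, with kernel $J$. The algebra $B$ has the LP \cite[Theorem 13.1.3]{BO}, so it suffices to find a ccp splitting of $p$. The set of liftable ccp maps on a separable $C^*$-algebra is closed in the point-norm topology \cite[Lemma C.2]{BO}. So it is enough to find ccp maps $\psi_i\colon C^*\Gamma\to B$ with $p\psi_i(g)\to g$ for all $g\in\Gamma$.

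Take a flat connection on $X$ with fibres $C^*\Gamma$ whose holonomy at $x_0$ is the inclusion $\Gamma\subseteq C^*\Gamma$. Construction \ref{completion} gives a representation $u$ of $W$ in $M_n(C^*\Gamma)$, where $n=|X^{(0)}|$. The diagonal entry of $u(g)$ at $x_0$ is $g$.

Lift the $u_k$ to self-adjoint contractions $a_k\in M_n(B)$. Choose $c_i$ so that $(1-c_i)$ is a quasicentral approximate unit for $M_n(J)$ in $M_n(B)$. Lemma \ref{cutoff} applies, and the resulting symmetries satisfy $p(w_{k,i})=u_k\otimes\sigma_k$.

Dilatability, applied to the associated constant connections, gives representations $\rho_i$ of $\Gamma$ in matrix algebras over $B$, and isometries $v_i$, with $\|v_i^*\rho_i(g)v_i-w_i(g)\|\to0$ for all $g$. Let $\psi_i(a)$ be the diagonal entry of $v_i^*\rho_i(a)v_i$ at $\delta_{x_0}\otimes e$. These maps are ccp, and $p\psi_i(g)\to g$.
\end{proof}

\begin{proposition}\label{rfd}
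If $\Gamma$ is dilatable, or very flexibly stable with respect to the operator norm, then it is RFD.
\end{proposition}

\begin{proof}
Consider a state on $C^*\Gamma$, with GNS representation $\pi$ and cyclic vector $\zeta$. Take a flat connection with holonomy $\pi$ at $x_0$. Let $u$ be the representation of $W$ on $\cH$ given by Construction \ref{completion}, and regard $\zeta$ as a vector in $H_{x_0}\subseteq\cH$.

Let $(c_i)$ be an approximate unit for the compact operators on $\cH$ that consists of finite-rank operators and asymptotically commutes with each $u_k$ \cite{Arv}. Apply Lemma \ref{cutoff} with $a_k=u_k$. Since $c_i\to1$ strongly, we have $w_{k,i}\to u_k\otimes\sigma_k$ strongly.

Let $\cH_i$ be the range of $c_i$. The finite-dimensional space $\cH_i\otimes E$ is invariant under each $w_{k,i}$. Let $\phi_i(g)$ be the restriction of $w_i(g)$ to this space. Then $(\phi_i)$ is an asymptotic representation for the operator norm. Choose unit vectors $\zeta_i\in\cH_i$ converging to $\zeta$. For all $g\in\Gamma$,
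\[\langle\zeta_i\otimes e,\phi_i(g)(\zeta_i\otimes e)\rangle\to\langle\zeta,\pi(g)\zeta\rangle.\]
Under either hypothesis, there are finite-dimensional representations $\rho_i$ and isometries $v_i$ with $\|v_i^*\rho_i(g)v_i-\phi_i(g)\|\to0$. So every state on $C^*\Gamma$ is a weak-$*$ limit of vector states of finite-dimensional representations. These representations therefore separate points.
\end{proof}

\section{Property FD}\label{s:fd}

We now prove Theorem \ref{fin thm}. The proof is independent of the previous three sections.

\subsection{Extending partial isometries}

A matrix $G$ indexed by a set $\Omega$ is \emph{invariant} under a partial injection $p$ of $\Omega$ if $G(pa,pb)=G(a,b)$ for all $a,b$ in the domain of $p$.

\begin{lemma}\label{eppa}
Let $\cM$ be a finite-dimensional $C^*$-algebra, let $\Omega$ be a finite set, and let $(p_s)_{s\in U}$ be finitely many partial injections of $\Omega$. Let $G\in M_\Omega(\cM)$ be positive, invertible, and invariant under each $p_s$.

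Then there are a finite set $\Omega'\supseteq\Omega$, permutations of $\Omega'$ extending the $p_s$, and a positive invertible $G'\in M_{\Omega'}(\cM)$ that extends $G$ and is invariant under these permutations.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the real vector space of self-adjoint elements of $M_\Omega(\cM)$ that are invariant under each $p_s$, and let $\mathcal L_+$ be its positive cone. Let $\mathcal P\subseteq\mathcal L_+$ consist of the matrices that extend as in the statement, with $G'$ positive but not necessarily invertible. This is a convex cone: given two extensions, embed $\Omega$ diagonally in $\Omega_1'\times\Omega_2'$ and add the pulled-back matrices.

We claim that $\mathcal P$ is dense in $\mathcal L_+$. Let $G_0\in\mathcal L_+$. There are $\cM$-valued random variables $(\chi_a)_{a\in\Omega}$ such that $\mathbb E[\chi_a^*\chi_b]=G_0(a,b)$ and
\begin{equation}\label{law}
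(\chi_a)_{a\in\mathrm{dom}\,p_s}\ \text{ and }\ (\chi_{p_sa})_{a\in\mathrm{dom}\,p_s}\ \text{ have the same law, for each }s.
\end{equation}
Indeed, treat the simple summands of $\cM$ independently. For a summand $M_d(\C)$, take the rows of the $d\times d|\Omega|$ matrix $(\chi_a)_a$ to be independent centred complex Gaussian vectors with covariance $G_0/d$. The law of any subfamily then depends only on the corresponding submatrix of $G_0$.

Now apply one and the same function $\cM\to\cM$, with finite range $\Sigma$, to each $\chi_a$. This preserves \eqref{law}, and for a suitable function it changes the second moments arbitrarily little. The probability measures on $\Sigma^\Omega$ that satisfy \eqref{law} form a polytope defined over $\mathbb Q$. So after another small change we may assume that all probabilities are rational.

The $\chi_a$ can then be realized as functions on a finite set $Z$ with the uniform measure. By \eqref{law}, there are permutations $\pi_s$ of $Z$ with $\chi_{p_sa}=\chi_a\circ\pi_s^{-1}$ for all $a\in\mathrm{dom}\,p_s$. These permutations act on the finite set $\Sigma^Z$, preserving the positive matrix
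\[(f,f')\mapsto\frac1{|Z|}\sum_{z\in Z}f(z)^*f'(z).\]
Extend each $p_s$ to a permutation of $\Omega$ in any way, and embed $\Omega$ in $\Omega'=\Omega\times\Sigma^Z$ by $a\mapsto(a,\chi_a)$. This shows that the matrix of second moments lies in $\mathcal P$, and proves the claim.

A convex subset of a finite-dimensional space has the same interior as its closure. For small $\eta>0$, the matrix $G-\eta1$ lies in the interior of $\mathcal L_+$ in $\mathcal L$, and hence in $\mathcal P$. Extend it, and add $\eta1$ to the extension.
\end{proof}

\subsection{Right-angled Artin groups}

Let $A$ be the right-angled Artin group of a finite graph $(I,\sim)$. We first make the image of one free subgroup finite, while keeping all of the relations of $A$.

\begin{proposition}\label{independent}
Let $J\subseteq I$ be a set of pairwise non-adjacent vertices. Let $u$ be a unitary representation of $A$ on a finite-dimensional space $H$, and let $0<r<1$. Then there are a finite-dimensional unitary representation $\rho$ of $A$ with $\rho(A_J)$ finite, and an isometry $v$, such that $\|\rho(k)v-vu_k\|\le\sqrt{2(1-r)}$ for all $k\in I$.
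\end{proposition}

\begin{proof}
For $U\subseteq J$, let $\cM_U\subseteq\mathcal B(H)$ be the commutant of
\[\{u_k:k\in I\setminus J,\ U\subseteq\lk(k)\}.\]
These algebras increase with $U$, and $u_s\in\cM_{\{s\}}$ for $s\in J$.

By induction on $|U|$, we construct a finite set $\Omega_U$, an action $\lambda_U$ of the free group $A_U$ on it, and an invertible matrix $R_U\in M_{\Omega_U}(\cM_U)$. We regard $\lambda_U(s)$ and $R_U$ as operators on $K_U=H^{\Omega_U}$. We require the following.
\begin{enumerate}[(a)]
\item $\Omega_U\cap\Omega_{U'}=\Omega_{U\cap U'}$.
\item If $U'\subseteq U$, then $R_U$ restricts to $R_{U'}$ on $K_{U'}$, and $\lambda_U(s)$ restricts to $\lambda_{U'}(s)$ for $s\in U'$.
\item $R_U^*R_U$ is invariant under $A_U$. Equivalently, $\rho_U(s)=R_U\lambda_U(s)R_U^{-1}$ is unitary for $s\in U$.
\end{enumerate}
New elements are always chosen distinct from all earlier ones. We also use the following block factorization: if $R$ is invertible, then a positive invertible extension of $R^*R$ can be written as
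\begin{equation}\label{chol}
\begin{pmatrix}R^*R&C\\C^*&C'\end{pmatrix}=\hat R^*\hat R,\qquad
\hat R=\begin{pmatrix}R&(R^*)^{-1}C\\0&(C'-C^*(R^*R)^{-1}C)^{1/2}\end{pmatrix}.
\end{equation}

Start with $\Omega_\varnothing=\{o\}$ and $R_\varnothing=1$, so $K_\varnothing=H$. For $U=\{s\}$, apply Lemma \ref{eppa} over $\cM_{\{s\}}$ to the set $\{o,o_s\}$, the partial injection $o\mapsto o_s$, and the matrix
\[\begin{pmatrix}1&ru_s\\ru_s^*&1\end{pmatrix}.\]
This gives $\Omega_{\{s\}}$ and $\lambda_{\{s\}}$. Then \eqref{chol} with $R=R_\varnothing$ gives $R_{\{s\}}$. The compression of $\rho_{\{s\}}(s)$ to $K_\varnothing$ is $ru_s$.

Now let $|U|\geq2$, and put $\Omega=\bigcup_{U'\subsetneq U}\Omega_{U'}$. By (a) and (b), the $R_{U'}$ fit together to form a matrix $R\in M_\Omega(\cM_U)$. It is surjective on $H^\Omega$, and so invertible. Similarly, for $s\in U$ the $\lambda_{U'}(s)$ fit together to form a permutation $p_s$ of $\bigcup_{s\in U'\subsetneq U}\Omega_{U'}$.

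We check that $R^*R$ is invariant under $p_s$. Let $U'$ and $U''$ be proper subsets of $U$ containing $s$. The unitaries $\rho_{U'}(s)$ and $\rho_{U''}(s)$ preserve $K_{U'\cap U''}$ and agree there. By (a), the orthogonal complements of this subspace in $K_{U'}$ and in $K_{U''}$ are orthogonal to each other. Hence
\[\langle\rho_{U'}(s)\zeta',\rho_{U''}(s)\zeta''\rangle=\langle\zeta',\zeta''\rangle\qquad(\zeta'\in K_{U'},\ \zeta''\in K_{U''}),\]
which is the required invariance. Lemma \ref{eppa} and \eqref{chol} now give $\Omega_U$, $\lambda_U$ and $R_U$. This completes the construction.

We define $\rho$ on $K_J$. For $s\in J$, put $\rho(s)=\rho_J(s)$. These operators generate a finite group. For $k\notin J$, put $U_k=J\cap\lk(k)$. Let $\rho(k)$ act by $u_k$ on each coordinate in $\Omega_{U_k}$, and by the identity on the other coordinates.

If $k\sim l$ lie outside $J$, then $\rho(k)$ and $\rho(l)$ commute coordinate by coordinate. If $k\notin J$ and $s\in U_k$, then $\rho(s)$ preserves $K_{U_k}$ and acts on it by a matrix over $\cM_{U_k}$. So it commutes with $\rho(k)$. Thus $\rho$ is a representation of $A$.

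Let $v$ be the inclusion of $K_\varnothing$. For $k\notin J$ we have $\rho(k)v=vu_k$. For $s\in J$ we have $v^*\rho(s)v=ru_s$, and so $\|\rho(s)v-vu_s\|^2=2(1-r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fin thm}]
Call a finite-dimensional representation of a countable group \emph{approximable} if it satisfies the conclusion of the theorem. This property passes to subrepresentations, to pullbacks along homomorphisms, and to representations induced from finite-index subgroups.

We use induction on the chromatic number of the defining graph. The empty graph gives the trivial group. Otherwise, let $J$ be one colour class of an optimal colouring. By Proposition \ref{independent} and a diagonal argument, we may assume that $F=u(A_J)$ is finite.

For $k\notin J$, let $F_k\le F$ be generated by the $u_s$ with $s\in J\cap\lk(k)$. Form a finite graph whose vertices are the pairs $(k,gF_k)$ with $k\notin J$ and $g\in F$. Join $(k,gF_k)$ to $(l,gF_l)$ whenever $k\sim l$ and $g\in F$. Let $A'$ be its right-angled Artin group, on which $F$ acts by permuting the generators.

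There is a homomorphism $A\to A'\rtimes F$ sending $s\in J$ to $u_s$, and $k\notin J$ to $(k,F_k)$. There is also a representation $u'$ of $A'\rtimes F$ on $H$ that is tautological on $F$ and sends $(k,gF_k)$ to $gu_kg^{-1}$. Its pullback to $A$ is $u$.

Colouring $(k,gF_k)$ with the colour of $k$ shows that the new graph has smaller chromatic number. So $u'|_{A'}$ is approximable. Since $A'$ has finite index, $u'$ is contained in the representation induced from $u'|_{A'}$. Hence $u'$ and $u$ are approximable.
\end{proof}

\begin{corollary}\label{rfd fd}
Let $X$ be a connected tidy cube complex. If $\Gamma=\pi_1X$ is RFD, then it is FD.
\end{corollary}

\begin{proof}
Let $0\ne a\in C^*\Gamma$, and choose a finite-dimensional representation $\pi$ with $\pi(a)\ne0$. Apply Construction \ref{completion} to a flat connection with holonomy $\pi$. This gives a finite-dimensional representation of $W$ whose pullback along $\Gamma\to A\to W$ contains $\pi$. By Theorem \ref{fin thm}, $\pi$ is approximable. So $\pi(a)=\lim v_i^*\rho_i(a)v_i$ for representations $\rho_i$ of $\Gamma$ with finite image, and some $\rho_i(a)$ is non-zero.
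\end{proof}

\section{The dichotomy and very flexible stability}\label{s:end}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a finite-index subgroup $\Gamma_1\le\Gamma$ that is the fundamental group of a tidy cube complex. Every finite-index subgroup of $F_2\times F_2$ contains a copy of $F_2\times F_2$. So condition (i) holds for $\Gamma$ if and only if it holds for $\Gamma_1$.

Assume (i). Then $\Gamma_1$ is dilatable by Theorem \ref{dil thm}. It has the LP by Proposition \ref{lp}, and it is FD by Proposition \ref{rfd} and Corollary \ref{rfd fd}. Theorem \ref{known}(i) gives (ii) and (iv) for $\Gamma$. Theorem \ref{known}(ii) then gives (vi), and the last assertion of the theorem.

The implications (ii)$\Rightarrow$(iii) and (iv)$\Rightarrow$(v) are immediate. Each of (iii) and (v) implies (i), by parts (i) and (iii) of Theorem \ref{known}.

Finally, assume (vi). The usual formula for induced representations turns an operator norm asymptotic representation $(\phi_i)$ of $\Gamma_1$ into one of $\Gamma$, whose restriction to $\Gamma_1$ has $(\phi_i)$ as a direct summand. So $\Gamma_1$ is also very flexibly stable with respect to the operator norm. It is RFD by Proposition \ref{rfd}, and hence does not contain $F_2\times F_2$. This gives (i).
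\end{proof}

\end{document}
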